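\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[mathscr]{euscript}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\ms}[1]{{\mathscr #1}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{Phase selection and nucleation for a reaction-diffusion model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study spin flips with strictly positive local rates, combined with fast stirring, in any dimension. Farf\'an, Landim and Tsunoda asked whether the stationary state concentrates on the global minima of the potential of the hydrodynamic equation. We show that this is false in general: on small tori a different, explicit potential selects the phase. If the global minimum is unique, it is true on all large tori and on the infinite lattice, with large deviations of volume order. For a double well we then describe the decay of the rejected phase in infinite volume. Its lifetime is $\exp\{N^d\Gamma/(d+1)+o(N^d)\}$, where $\Gamma$ is a quasi-potential, and on this scale the density converges to the Kolmogorov--Johnson--Mehl--Avrami model. Neither reversibility nor attractiveness is assumed.
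\end{abstract}

\maketitle

\section{Introduction}

A system in thermal equilibrium settles in the phase of lowest free energy, and the other phases decay through the nucleation and growth of droplets. Out of equilibrium, the Macroscopic Fluctuation Theory \cite{mft} replaces the free energy by the quasi-potential, which solves a time-dependent variational problem and can seldom be computed. Which phase is selected, and how it is reached, then become questions about the dynamics.

A basic model for these questions was introduced by De Masi, Ferrari and Lebowitz \cite{dfl}. Particles are stirred at a high rate and are created and annihilated according to a local rule. On the macroscopic scale the density solves
\begin{equation}\label{rd}
\partial_t\rho=(1/2)\Delta\rho+F(\rho),\qquad F=B-D=-V',
\end{equation}
where $B$ and $D$ are the mean birth and death rates. The dynamical large deviations on the one-dimensional torus are the subject of \cite{jlv,bl,lt}. In that setting Farf\'an, Landim and Tsunoda \cite{flt} derived the static large deviations and showed that the stationary state avoids the unstable solutions of \eqref{rd}. They conjectured that it concentrates on the global minima of $V$, and they asked for a description of the metastable behavior when $V$ has two wells. Later work established rapid mixing for convex potentials and attractive rates \cite{tt}, an exponential lower bound on the mixing time when there are several wells \cite{ts}, and the critical fluctuations \cite{dl}.

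Our first two results show that the answer to the conjecture depends on the size of the system. Theorem \ref{large} proves it, in every dimension, on all sufficiently large tori and on $\Z^d$, whenever the global minimum of $V$ is unique. Theorem \ref{small} states that on small tori the stationary state concentrates instead on the global minima of a primitive of $\log(D/B)$. The two rules may disagree, even under all the hypotheses of \cite{flt}. The conjecture is thus false in general, and the stationary state can jump from one phase to another when the volume grows. Such an exchange of stability was predicted for the Schl\"ogl model by T\u anase-Nicola and Lubensky \cite{tl}. That the depth of the wells decides survival under fast stirring was discovered by Durrett and Neuhauser \cite{dn} for models with an absorbing state.

The third result, Theorem \ref{avrami}, gives the full scaling limit of the decay of a metastable phase in infinite volume. Droplets of the stable phase appear according to a Poisson process in space-time and expand with the speed of the travelling wave. This is the picture proposed by Kolmogorov, Johnson and Mehl, and Avrami \cite{ko,jm,av}. For the kinetic Ising model, the logarithm of the infinite-volume lifetime was found in \cite{ds,ss,cm}, where the exponent $1/(d+1)$ appears, and the first nucleation time in large boxes was computed in \cite{bhs}. These works rest on the Gibbs measure. Here the stationary state is unknown and the dynamics need not be monotone.

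\section{Notation and Results}

The letters $C$ and $\mf c$ denote positive finite constants which do not depend on $N$ and whose value may vary. The open ball of $\R^d$ with center $\theta$ and radius $r$ is $\bb B(\theta,r)$, and $\bb B_r=\bb B(0,r)$.

\subsection{Reaction-diffusion model}

Fix $d\ge1$ and a length $L\in(0,\infty]$. If $L<\infty$, the scaling parameter $N$ is a positive number such that $LN$ is an integer, and the lattice is $(\Z/LN\Z)^d$. Its configurations are identified with periodic elements of $\{0,1\}^{\Z^d}$. If $L=\infty$, then $N$ is an integer and the lattice is $\Z^d$.

Let $c$ be a strictly positive cylinder function, with minimum $\underline c$ and maximum $\bar c$. We write $\eta^{x,y}$ and $\eta^x$ for the configurations obtained from $\eta$ by an exchange and by a flip, and $\tau_x\eta=\eta(x+\cdot)$. The process $\eta_t$ has generator $N^2\mc L_K+\mc L_G$, where
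\[
\mc L_Kf(\eta)=\frac12\sum_{\{x,y\}}[f(\eta^{x,y})-f(\eta)],\qquad
\mc L_Gf(\eta)=\sum_xc(\tau_x\eta)[f(\eta^x)-f(\eta)],
\]
and the first sum runs over nearest-neighbor bonds. Its law is $\bb P_\eta$ and its filtration is $(\mc F_t)$. For $d=1$ and $L<\infty$, speeding up time by $L^2$ gives the model of \cite{flt} with $LN$ sites and flip rate $L^2c$.

We use the following construction. Each bond carries a Poisson clock of rate $N^2/2$, at whose rings the two occupation variables are exchanged. Following the exchanges from a site defines a \emph{stirring path}, which is a simple random walk. Each site $x$ carries a birth clock and a death clock of rate $\bar c$, with independent marks uniform on $[0,\bar c]$. A birth ring at an empty site, or a death ring at an occupied one, causes a flip if the mark is below $c(\tau_x\eta)$. Processes which share the clocks form the \emph{basic coupling}. Counting chains of rings gives a constant $C_0$ with the following property.
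\begin{itemize}
\item[(P)] For $r\ge1$, outside an event of probability $e^{-r}$, the path $(\eta_t(x))_{t\le r}$ is determined by the clocks and the initial configuration within distance $C_0N^2r$ of $x$.
\end{itemize}

\subsection{Hydrodynamics}

Let $\M$ be the set of measurable functions $\gamma:\R^d\to[0,1]$ with the weak-$*$ topology of $L^\infty$. It is compact and metrizable. Numbers are identified with constant profiles, $\tau_\theta\gamma=\gamma(\theta+\cdot)$ and $\lan\gamma,G\ran=\int\gamma G$. The profile of a configuration is $\pi(\eta)(\theta)=\eta(\lfloor N\theta\rfloor)$, and $\pi_t=\pi(\eta_t)$.

Let $\nu_\rho$ be the Bernoulli product measure with density $\rho$. For a cylinder function $\psi$ put $\tilde\psi(\rho)=\int\psi\,d\nu_\rho$. The polynomials $B$ and $D$ are obtained in this way from $[1-\eta(0)]c(\eta)$ and $\eta(0)c(\eta)$. Thus $B=(1-\rho)\widehat B$ and $D=\rho\widehat D$ with $\widehat B,\widehat D>0$ on $[0,1]$. In particular $F(0)>0>F(1)$. We denote by $S_t\gamma$ the solution of \eqref{rd} on $\R^d$ with initial profile $\gamma\in\M$, and by $P_t$ the semigroup of $(1/2)\Delta$.

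\subsection{The support of the stationary measure}

Let $g_-\le g_+$ be the smallest and the largest global minimizer of $V$ on $[0,1]$.

\begin{theorem}\label{large}
There exists $L_0<\infty$, depending only on $d$ and $c$, with the following property. Let $\e>0$ and let $G$ be a continuous probability density with compact support in $\R^d$. There exists $\mf c>0$ such that, for every finite set $A\subset\{0,1,\dots\}^d$,
\[
\limsup_{N\to\infty}\frac1{N^d}\log\sup_{L,\mu}\,
\mu\big(\lan\tau_z\pi,G\ran\notin[g_--\e,g_++\e]\text{ for all }z\in A\big)\le-\mf c\,|A| .
\]
The supremum is over all $L\in[L_0,\infty]$ with $A\subset[0,L-1]^d$ and all stationary probability measures $\mu$.
\end{theorem}

Hence, if $V$ has a unique global minimizer, every stationary state concentrates on it for all $L\ge L_0$. To describe small systems, let
\[
U(\rho)=\int_0^\rho\log\frac{D(r)}{B(r)}\,dr .
\]
This function has the same critical points as $V$.

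\begin{theorem}\label{small}
There exists $L_1>0$, depending only on $d$ and $c$, such that for every $L\le L_1$ the law of $\pi$ under the stationary measure concentrates, as $N\to\infty$, on the constant profiles which minimize $U$.

Moreover, there are nearest-neighbor attractive rates, with $B$ and $D$ concave and $F$ cubic, for which $U$ and $V$ have unique and distinct global minimizers.
\end{theorem}

\subsection{Dynamical large deviations}

A \emph{path} is a continuous function from a time interval to $\M$. Let $\chi(r)=r(1-r)$. For a smooth function $G$ with compact support in the interior of the space-time domain of a path $\rho$, set
\[
J_G(\rho)=-\iint\Big\{\rho\,\big(\partial_tG+\tfrac12\Delta G\big)+\tfrac12\chi(\rho)|\nabla G|^2+B(\rho)(e^G-1)+D(\rho)(e^{-G}-1)\Big\}.
\]
For an open set $O$, the \emph{cost} of $\rho$ in $O$ is $I_O(\rho)=\sup\{J_G(\rho):G\in C_c^\infty(O)\}$. We write $I(\rho)$ for the cost in the whole domain.

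\subsection{The decay of the metastable phase}

Let $L=\infty$ and assume that $V$ is an unbalanced double well:
\begin{itemize}
\item[(H)] $F$ has exactly three zeros $m_-<m_0<m_+$ in $[0,1]$, they are simple, and $V(m_+)<V(m_-)$.
\end{itemize}
By \cite{fm}, there is a unique $v_*>0$ for which $q''/2+v_*q'+F(q)=0$ has a decreasing solution with $q(-\infty)=m_+$ and $q(+\infty)=m_-$. Let $\mc U$ be the set of profiles $\gamma$ such that $S_t\gamma\to m_+$ locally uniformly. The \emph{nucleation cost} is
\[
\Gamma=\inf\big\{I(\rho):T>0,\ \rho\in C([0,T],\M),\ \rho_0=m_-,\ \rho_T\in\mc U\big\}.
\]
Consider the backward cones
\[
\bb K_v(s,y)=\{(s',y'):0\le s'\le s,\ |y'-y|\le v(s-s')\}
\]
and a Poisson point process of unit intensity on $\R_+\times\R^d$. Put $\Xi(s,y)=m_+$ if it has a point in $\bb K_{v_*}(s,y)$, and $\Xi(s,y)=m_-$ otherwise. The field $\Xi$ is the Kolmogorov--Johnson--Mehl--Avrami model.

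A sequence of configurations $\eta^N$ is \emph{prepared} if $\tau_{\theta_N}\pi(\eta^N)\to m_-$ for every sequence $\theta_N$ in $\R^d$.

\begin{theorem}\label{avrami}
Assume {\rm(H)}. Then $0<\Gamma<\infty$, and there is a sequence $t_N$ with
\begin{equation}\label{tN}
\lim_{N\to\infty}\frac1{N^d}\log t_N=\frac\Gamma{d+1}
\end{equation}
for which the following holds. Start from a prepared sequence, and let $(t_i^N,\theta_i^N)/t_N$ converge to $(s_i,y_i)\in(0,\infty)\times\R^d$ for $1\le i\le k$. Then
\[
\big(\tau_{\theta_i^N}\pi_{t_i^N}\big)_{i\le k}\longrightarrow\big(\Xi(s_i,y_i)\big)_{i\le k}\qquad\text{in distribution.}
\]
Moreover, for $s>0$ the law of $\eta_{st_N}$ converges weakly to
\[
e^{-\lambda s^{d+1}}\nu_{m_-}+\big(1-e^{-\lambda s^{d+1}}\big)\nu_{m_+},\qquad\lambda=\frac{|\bb B_1|\,v_*^d}{d+1}.
\]
\end{theorem}

\subsection{Comments and Remarks}

Apart from (H) in Theorem \ref{avrami}, the rates are only required to be local and strictly positive. If $V$ has several global minimizers, Theorem \ref{large} confines the density to their convex hull and does not choose among them. We do not determine the selected phase for $L_1<L<L_0$. The scale $t_N$ is defined in \eqref{deft} through a nucleation probability, and we do not compute its subexponential prefactor.

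Theorem \ref{large} rests on an asymmetry. A droplet of the deepest well can be created at a cost independent of the volume, whereas removing all such droplets has a cost proportional to the volume.

Theorem \ref{avrami} needs two further ingredients. Proposition \ref{tip} shows that a profile which does not relax to $m_-$ can be tipped into $\mc U$ at an arbitrarily small cost. Its proof is a quantitative form of the sliding method \cite{bn}. The statement is related to the threshold results of \cite{po} and to the absence of non-constant stable solutions proved in \cite{lwww}. Proposition \ref{memory} shows that inside the metastable phase the process forgets its initial configuration, up to a superexponentially small error. We prove it by path coupling \cite{bd}. In the absence of attractiveness, discrepancies of opposite signs have to be annihilated. To do so we condition on the other particles, as in \cite{mo}, and apply an entropy argument in the spirit of \cite{bdky}.

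Sections \ref{s3}--\ref{s5} are analytic and deal with equation \eqref{rd}, the rate function and the nucleation cost. Section \ref{s6} contains large deviations estimates which are uniform in the volume. Theorems \ref{large} and \ref{small} are proved in Section \ref{s7}, except for the example, which is given in Section \ref{s10}. Sections \ref{s8} and \ref{s9} prove Theorem \ref{avrami}.

\section{The reaction-diffusion equation}\label{s3}

We recall some standard facts. The semigroup $S_t$ preserves order and satisfies $|S_t\gamma-S_t\gamma'|\le e^{Ct}P_t|\gamma-\gamma'|$. For $t>0$ it is continuous from $\M$ to $C^2_{\rm loc}$. The \emph{entire solutions}, that is, the $[0,1]$-valued solutions on $\R\times\R^d$, form a compact set for local smooth convergence and have uniformly bounded gradients. Under (H), comparison with the equation $\dot x=F(x)$ shows that they take values in $[m_-,m_+]$.

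\begin{lemma}\label{invade}
Let $0<a<g_-$ be such that $F>0$ on $[a,g_-)$. If $R$ is large, then $\liminf_{t\to\infty}S_t(a\mathbf 1_{\bb B_R})\ge g_-$ locally uniformly.
\end{lemma}

\begin{proof}
Minimize $\int_{\bb B_r}\{|\nabla\phi|^2/4+V(\phi)-V(g_-)\}$ over $\phi\in H_0^1(\bb B_r)$ with $0\le\phi\le g_-$. Since $F(0)>0=F(g_-)$, a minimizer $\phi$ is a stationary solution of \eqref{rd} in $\bb B_r$, and $\max\phi<g_-$. The minimum is $O(r^{d-1})$, while $V-V(g_-)$ has a positive minimum on $[0,a]$. Hence $\max\phi>a$ for large $r$.

Extended by $0$, $\phi$ is a subsolution and not a solution. Thus $S_t\phi>\phi$, and $S_t\phi$ increases to a stationary solution $\Phi$. The set of $y$ such that $\Phi>\tau_y\phi$ everywhere contains $0$ and is open. It is also closed, because $\Phi\ge\tau_y\phi$ implies $\Phi\ge S_1\tau_y\phi>\tau_y\phi$. Therefore $\Phi\ge\max\phi>a$, and comparison with the ODE gives $\Phi\ge g_-$.

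Finally $S_ta>\max\phi$ for some $t$, so that $S_t(a\mathbf 1_{\bb B_R})\ge\phi$ for large $R$.
\end{proof}

Fix such an $a$. Choose $R_0$ so large that the lemma holds with $R=R_0$ and that $S_1(g_-\mathbf 1_{\bb B_{2R_0}})>a$ on the closure of $\bb B_{R_0}$. The set of \emph{droplets} is
\[
\ms D=\big\{\gamma\in\M:S_1(\gamma\mathbf 1_{\bb B_{2R_0}})\ge a\text{ on }\bb B_{R_0}\big\}.
\]
It is closed, it depends only on the restriction of $\gamma$ to $\bb B_{2R_0}$, and its interior $\ms D^\circ$ contains every $\gamma\ge g_-$. By the lemma and compactness, for each $r$ and all large $t$,
\begin{equation}\label{spread}
\tau_\theta S_t\gamma\in\ms D^\circ\qquad\text{for all }\gamma\in\ms D,\ |\theta|\le r .
\end{equation}
Under (H) we have $g_\pm=m_+$, and $\mc U=\bigcup_tS_t^{-1}(\ms D^\circ)$ is open. In that case we fix $\kappa,\delta_0>0$ such that
\[
F'\le-2\kappa\quad\text{on}\quad[m_--3\delta_0,m_-+3\delta_0]\subset(0,m_0).
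\]
The next lemma is a form of the classical spreading estimates \cite{aw,fm}.

\begin{lemma}\label{speed}
Assume {\rm(H)} and let $t$ be large, depending on $v>0$.
\begin{itemize}
\item[(i)] If $v<v_*$, then \eqref{spread} holds with $r=vt$.
\item[(ii)] If $v>v_*$ and $\gamma\le m_-+\delta_0$ on $\bb B_{vt}$, then $S_t\gamma\le m_-+\delta_0/2$ on $[0,1]^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $v_1$ strictly between $v$ and $v_*$. Let $q_\pm$ be the waves of $F\pm\delta$. Their speeds and their limits at infinity tend to those of $q$ as $\delta\to0$. Let $\psi$ be smooth and equal to $|\theta|$ outside $\bb B_R$, with $0\le\psi\le R$ on $\bb B_R$, $|\nabla\psi|\le1$ and $|\Delta\psi|\le C/R$.

For small $\delta$ and then large $R$, the function $q_-(\psi(\theta)-2R-v_1s)$ is a subsolution in case (i). In case (ii), $q_+(r-v_1s-\psi(\theta))$ is a supersolution as long as $r-v_1s\ge2R$. Indeed, in both cases the error terms $q_\pm'\Delta\psi$ and $q_\pm''(1-|\nabla\psi|^2)$ are absorbed by $\delta$.

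After a fixed time, the solution in (i) lies above the first barrier at $s=0$, by Lemma \ref{invade} and comparison with the ODE. Likewise the solution in (ii) lies below the second barrier at $s=0$, with $r=vt-C$. The comparison principle gives both claims.
\end{proof}

\section{The dynamical rate function}\label{s4}

We first write the cost in terms of a current $j$ and of birth and death fluxes $\mf b,\mf d\ge0$, as in \cite{bl}. Let $\Phi(r)=r\log r-r+1$ and
\[
\ms L(\rho,j,\mf b,\mf d)=\frac{|j|^2}{2\chi(\rho)}+B(\rho)\,\Phi\Big(\frac{\mf b}{B(\rho)}\Big)+D(\rho)\,\Phi\Big(\frac{\mf d}{D(\rho)}\Big).
\]
A term whose denominator vanishes is $0$ if its flux vanishes, and $+\infty$ otherwise. Uniformly in $\rho$, the function $\ms L$ is superlinear in $(j,\mf b,\mf d)$, and it dominates a multiple of $|j|^2$ and of $|x|\wedge x^2$ for $x=\mf b-B(\rho)$ and $x=\mf d-D(\rho)$.

\begin{lemma}\label{flux}
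$I_O(\rho)$ is the minimum of $\int_O\ms L(\rho,j,\mf b,\mf d)$ over all locally integrable fluxes such that
\begin{equation}\label{cont}
\partial_t\rho=(1/2)\Delta\rho-\nabla\cdot j+\mf b-\mf d\qquad\text{in }O .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\rho$. For a distribution $f$, minimize $\int_O\ms L$ subject to $-\nabla\cdot j+\mf b-\mf d=f$. The level sets of $\int_O\ms L$ are weakly compact in $L^1_{\rm loc}$. Hence the minimum is attained when it is finite, and it is a convex, lower semicontinuous function of $f$. Its Legendre transform at $G\in C_c^\infty(O)$ is $\int\{\chi|\nabla G|^2/2+B(e^G-1)+D(e^{-G}-1)\}$. Apply the Fenchel--Moreau theorem at $f=\partial_t\rho-(1/2)\Delta\rho$.
\end{proof}

The cost is therefore additive in time, and superadditive over disjoint open sets. Fix points $y_1,y_2,\dots$ such that the balls $\bb B(y_i,1/4)$ cover $\R^d$, and let $O_i=(0,T)\times\bb B(y_i,1/4)$.

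\begin{lemma}\label{compact}
Let $\rho^n$ be paths on $[0,T]$ with $\limsup_nI_{O_i}(\rho^n)<\infty$ for every $i$. Then a subsequence converges in $C([0,T],\M)$ and in $L^1_{\rm loc}$. Along it, $I_O(\lim\rho^n)\le\liminf I_O(\rho^n)$ for every $O$.
\end{lemma}

\begin{proof}
The optimal fluxes in $O_i$ are uniformly integrable, so \eqref{cont} gives equicontinuity in $\M$. For $\psi\in C_c^\infty(O_i)$ we have $(\partial_t-\Delta/2)(\psi\rho^n)=f^n+\nabla\cdot h^n$, with $f^n$ and $h^n$ bounded in $L^1$. The heat kernel and its gradient are integrable on $(0,T)\times\R^d$. By Duhamel's formula and the Riesz--Kolmogorov criterion, $\psi\rho^n$ is precompact in $L^1$. Finally, each $J_G$ is continuous in $L^1_{\rm loc}$.
\end{proof}

\begin{lemma}\label{gap}
Let $\mc C\subset C([0,T],\M)$ be a closed set which contains no solution of \eqref{rd}. There exist $\mf c>0$ and $m$ such that $\max_{i\le m}I_{O_i}(\rho)\ge\mf c$ for all $\rho\in\mc C$.
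\end{lemma}

\begin{proof}
Otherwise Lemma \ref{compact} produces $\rho\in\mc C$ with zero cost in every $O_i$. By Lemma \ref{flux}, $\rho$ solves \eqref{rd}.
\end{proof}

\section{The nucleation cost}\label{s5}

In this section (H) is in force. A \emph{control} is a triple $(E,H^+,H^-)$ of compactly supported functions on some $[0,T]\times\R^d$, with $E$ vector-valued, which are smooth except for finitely many jumps in time. It defines the equation
\begin{equation}\label{ctrl}
\partial_t\rho=(1/2)\Delta\rho-\nabla\cdot(\chi(\rho)E)+B(\rho)e^{H^+}-D(\rho)e^{H^-}.
\end{equation}
For each $\gamma\in\M$ there is a unique $[0,1]$-valued solution starting from $\gamma$. It depends continuously on $\gamma$, in $C([0,T],\M)$ and in $L^1_{\rm loc}$. The \emph{price} of the control is $\iint\ms L(\rho,\chi E,Be^{H^+},De^{H^-})$.

Let $\Psi(\gamma)$ be the infimum of the prices of the controls for which $\rho_T\in\mc U$. It is finite, as is seen by taking $H^+$ large on a large ball. It is translation invariant, and it is upper semicontinuous because $\mc U$ is open. Since one may wait before acting, $\Psi(\gamma)\le\Psi(S_t\gamma)$.

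\begin{lemma}\label{ancient}
Let $\rho$ be a path on $(-\infty,0]$. Suppose that, for some $T_0>0$, $S_{T_0}\rho_n\le m_-+\delta_0$ for all sufficiently negative integers $n$. Then
\[
I(\rho)+\Psi(\rho_0)\ge\Psi(m_-).
\]
Consequently $\Gamma=\Psi(m_-)$. Moreover, $0<\Gamma<\infty$.
\end{lemma}

\begin{proof}
We may assume that $I(\rho)<\infty$. After appending a nearly optimal control and shifting time, we may also assume that $\rho_0\in\mc U$. Let $(j,\mf b,\mf d)$ be optimal fluxes and put $r=\rho-m_-$.

\emph{Step 1: $r$ belongs to $L^2((-\infty,0]\times\R^d)$.} Translate $\rho$ by points $(t_k,\theta_k)$ with $t_k\to-\infty$. By Lemma \ref{compact}, a subsequence converges in $L^1_{\rm loc}$ to an entire solution. This solution is below $m_-+\delta_0$ at arbitrarily negative times, so it equals $m_-$.

Let $\beta=-F'(m_-)>0$, and let $\ms G_\beta$ be the space-time kernel of $e^{-\beta t}P_t$, $t>0$. By \eqref{cont}, $r=z+w$, where
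\[
z=\ms G_\beta*\big(-\nabla\cdot j+\mf b-B(\rho)-\mf d+D(\rho)\big),\qquad w=\ms G_\beta*\big(F(\rho)+\beta r\big).
\]
Since $\ms G_\beta$ and $\nabla\ms G_\beta$ are integrable, $z\in L^1+L^2$. As $r$ and $w$ are bounded, so is $z$, and hence $z\in L^2$. By the first paragraph, $w_t\to0$ uniformly as $t\to-\infty$. Moreover $|w|\le C\ms G_\beta*(z^2+w^2)$.

For very negative times this gives $|w|\le C\ms G_\beta*z^2+(\beta/2)\ms G_\beta*|w|$. Iterating, $|w|\le C\ms G_{\beta/2}*z^2$. Gronwall's inequality extends this bound up to time $0$, with a larger constant. Since $z^2\in L^2$, we obtain $w\in L^2$.

\emph{Step 2: smoothing.} Let $b_*=B(m_-)=D(m_-)$ and $X=(r,j,\mf b-b_*,\mf d-b_*)$. Equation \eqref{cont} is linear and homogeneous in $X$, and $X\in L^1+L^2$. Define $\ms L^0$ as $\ms L$, with $\widehat B$ and $\widehat D$ frozen at their values at $m_-$. Then $\ms L^0$ is a non-negative convex function of $X$ which vanishes at $0$, and
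\[
\ms L-\ms L^0=-(\mf b-b_*)\log\frac{\widehat B(\rho)}{\widehat B(m_-)}-(\mf d-b_*)\log\frac{\widehat D(\rho)}{\widehat D(m_-)}+\mf r(\rho),
\]
where $\mf r$ is smooth and $\mf r(\rho)=O(r^2)$.

Let $X^\delta=(1-\delta)X*\iota_\delta$, where $\iota_\delta$ is a space-time mollifier supported at positive times. By Jensen's inequality, $\int\ms L^0(X^\delta)\le\int\ms L^0(X)$. By Step 1, the integral of $\ms L-\ms L^0$ converges as $\delta\to0$. Hence $\limsup_{\delta\to0}\int\ms L(X^\delta)\le I(\rho)$. The final profile belongs to $\mc U$ for small $\delta$.

\emph{Step 3: truncation.} Fix $\delta$ and drop it from the notation. Now $X$ and its derivatives are bounded and in $L^2$. The density stays away from $0$ and $1$, and $\mf b,\mf d$ stay away from $0$. In such a range $\ms L(X)\le C|X|^2$.

Multiply $X$ by a smooth cutoff $\psi_R=\psi(t/R,\theta/R)$, with $\psi=1$ near the origin. Restore \eqref{cont} by adding to $\mf b$ the term
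\[
r\,(\partial_t-\Delta/2)\psi_R+\nabla\psi_R\cdot(j-\nabla r),
\]
which tends to $0$ uniformly. By dominated convergence, $\int\ms L$ converges to its previous value as $R\to\infty$. The new path starts from $m_-$ and ends in $\mc U$ for large $R$. It solves \eqref{ctrl} with $E=j/\chi$, $H^+=\log(\mf b/B)$ and $H^-=\log(\mf d/D)$, which form a control. This proves the inequality.

Clearly $\Gamma\le\Psi(m_-)<\infty$. The reverse inequality follows by extending a path which starts from $m_-$ by the constant $m_-$ in the past. Finally, take a path from $m_-$ to $\mc U$ and continue it by the flow. There is an integer $n$ with $\sup S_1\rho_n\le m_-+\delta_0<\sup S_1\rho_{n+1}$. No solution satisfies $\sup S_1\rho_0\le m_-+\delta_0\le S_1\rho_1(0)$, so Lemma \ref{gap} gives $\Gamma>0$.
\end{proof}

The next result excludes any intermediate structure in which the system could be trapped.

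\begin{proposition}\label{tip}
For every $\e>0$,
\[
\lim_{t\to\infty}\sup\big\{\|S_t\gamma-m_-\|_\infty:\Psi(\gamma)\ge\e\big\}=0 .
\]
In particular, $\Psi\le\Gamma$ on $\M$.
\end{proposition}

\begin{proof}
The second assertion follows from the first, from $\Psi(\gamma)\le\Psi(S_t\gamma)$ and from upper semicontinuity.

The set $\{\Psi\ge\e\}$ is compact, and it is stable under translations and under $S_t$. Let $\ms K$ be the set of entire solutions $u$ with $\Psi(u_t)\ge\e$ for all $t$. It is compact and invariant under space-time translations. It suffices to show that $\ms K$ has no element other than $m_-$. Suppose that it has one, and let $C_1$ bound the gradients of entire solutions.

\emph{Step 1.} By the hair-trigger effect \cite{aw}, every profile $\gamma\ge m_0$ other than $m_0$ belongs to $\mc U$. Hence $\Psi(m_0)=\Psi(m_+)=0$. A solution of the ODE with values in $(m_-,m_+)$ tends to $m_0$ as $t\to-\infty$. Therefore the only element of $\ms K$ which can be constant in space is $m_-$. This has two consequences.

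First, if $u\in\ms K$ and $\nabla u=|\nabla u|\,e$ for $t\le0$, with $e$ a fixed unit vector, then $u\equiv m_-$. Indeed, translating $u$ to infinity in the direction $e$ gives an element of $\ms K$ which is constant in space and lies above $u$.

Second, $a^*=\max\{u(0,0):u\in\ms K\}$ is larger than $m_0$. The case $a^*<m_0$ is excluded by comparison with the ODE, and $a^*=m_0$ by the strong maximum principle. By Lemma \ref{invade}, we may fix $a'\in(m_0,a^*)$ and $R$ with $a'\mathbf 1_{\bb B_R}\in\mc U$.

\emph{Step 2.} Let $u\in\ms K$ and let $w\ge u$ be a solution defined from time $s$ on. Say that $\mathrm Q(r,s)$ holds if
\[
w(t,\theta)\ge u(t,\theta+y)\quad\text{whenever }t\ge s,\ |y|\le r\text{ and }u(t,\theta+y)\ge m_-+\delta_0 .
\]
In that case $F'\le-\kappa$ between the two values wherever the inequality fails. The maximum principle then gives, for all $\theta$ and $|y|\le r$,
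\begin{equation}\label{tail}
u(t,\theta+y)-w(t,\theta)\le C_1r\,e^{-\kappa(t-s)} .
\end{equation}
We claim that there is an integer $n$ such that $\mathrm Q(r,s)$ implies $\mathrm Q((1+1/n)r,s+n)$ for all $u$, $w$ and $0<r\le R$.

Suppose not. After translations, there are $u_n$, $w_n$ and $r_n$ satisfying $\mathrm Q(r_n,-n)$, and points $y_n$ with $r_n<|y_n|\le(1+1/n)r_n$, such that
\[
u_n(0,y_n)\ge m_-+\delta_0,\qquad w_n(0,0)<u_n(0,y_n).
\]
Put $e_n=y_n/|y_n|$ and $z_n=[w_n-u_n(\cdot,\cdot+r_ne_n)]/r_n$. Then $z_n(0,0)\le C_1/n$, and $z_n(-t,\cdot)\ge-C_1e^{-\kappa(n-t)}$ by \eqref{tail}. The function $z_n$ solves a linear heat equation whose potential is bounded by $\|F'\|_\infty$. By the Feynman--Kac formula,
\[
z_n(0,0)\ge e^{-Ct}\big(P_t[z_n^+(-t,\cdot)]\big)(0)-C_1e^{Ct}e^{-\kappa(n-t)} .
\]
Hence $z_n(-t,\cdot)\to0$ in $L^1_{\rm loc}$ for every $t>0$. By \eqref{tail} again, for $|e|\le1$,
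\[
\frac{u_n(-t,\theta+r_ne)-u_n(-t,\theta+r_ne_n)}{r_n}\le z_n(-t,\theta)+C_1e^{-\kappa(n-t)} .
\]
Pass to a subsequence along which $u_n\to u$, $r_n\to r$ and $e_n\to e_0$. If $r=0$, we get $(e-e_0)\cdot\nabla u\le0$ for all $|e|\le1$. If $r>0$, then for every $\theta$ the function $e\mapsto u(-t,\theta+re)$ attains its maximum over the closed unit ball at $e_0$. In both cases $\nabla u=|\nabla u|e_0$ for $t\le0$. Since $u(0,re_0)\ge m_-+\delta_0$, this contradicts Step 1 and proves the claim.

\emph{Step 3.} Take $u\in\ms K$ with $u(0,0)=a^*$, and a small $\delta>0$. Start from $u_{-t_0-1}$, apply $H^+=\delta$ on $[-t_0-1,-t_0]\times\R^d$, and then follow \eqref{rd}. Call $w$ the resulting solution. Since $B(u)$ is bounded away from $0$, we have $w\ge u+\mf c\delta$ at time $-t_0$. By the comparison principle, $\mathrm Q(\mf c\delta/C_1,-t_0)$ holds. By Step 2, $\mathrm Q(R,0)$ holds if we take $t_0=C\log(1/\delta)$. Thus $w(0,\cdot)\ge a^*$ on $\bb B_R$.

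Now cut $H^+$ off smoothly outside $\bb B_{t_0^2}$. This changes $w(0,\cdot)$ on $\bb B_R$ by at most $C\exp(Ct_0-\mf ct_0^3)$, so the profile at time $0$ belongs to $\mc U$ for small $\delta$. The price of this control is at most $C\delta^2t_0^{2d}$, which vanishes as $\delta\to0$. This contradicts $\Psi(u_{-t_0-1})\ge\e$.
\end{proof}

Given $\e>0$, fix an integer $T_0=T_0(\e)$ and call a profile $\gamma$ \emph{active} if
\[
\max_{[0,1]^d}S_{T_0}\gamma\ge m_-+\delta_0 .
\]
The active profiles form a compact set. We take $T_0$ so large that $\Psi<\e$ on this set, that every droplet is active, and that $S_{T_0}0\ge m_--\delta_0$. For a trajectory $\rho$, a point $(n,z)\in\Z\times\Z^d$ is called active, or a droplet, if $\tau_z\rho_n$ is.

\section{Local large deviations}\label{s6}

We adapt the method of \cite{kov,jlv} so as to obtain bounds which are uniform in the volume. Let $\eta^{(\delta)}(x)$ be the average of $\eta$ over the cube of center $x$ and radius $\delta N$.

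\begin{lemma}\label{repl}
Let $\psi$ be a cylinder function, $G\in C_c([0,T]\times\R^d)$ and $\e>0$. Put
\[
R_t=N^{-d}\sum_{x\in\Z^d}G(t,x/N)\big\{\psi(\tau_x\eta_t)-\tilde\psi(\eta_t^{(\delta)}(x))\big\}.
\]
Then
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\frac1{N^d}\log\sup_{L\ge1,\,\eta}\bb P_\eta\Big[\,\Big|\int_0^TR_t\,dt\Big|>\e\Big]=-\infty .
\]
\end{lemma}

\begin{proof}
For the stirring process on a torus of side $\lceil N\rceil$, started from $\nu_{1/2}$, this is the superexponential estimate of \cite{kov}; see \cite[Theorem 10.3.1]{kl}. It holds uniformly in the initial configuration, because each configuration has probability at least $e^{-CN^d}$.

By a partition of unity, assume that $G$ is supported in a ball of radius $1/8$. Let $g\ge0$ be smooth, equal to $1$ near that ball, and supported in the concentric ball of radius $1/4$. Let $\xi_t$ be a stirring process on the auxiliary torus which has the same initial configuration and the same bond clocks as $\eta_t$ near the support of $g$. Put $Z_t=\sum_xg(x/N)|\eta_t(x)-\xi_t(x)|$.

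In this region the discrepancies are stirred, and they are created at a bounded rate per site. A summation by parts shows that the generator applied to $e^{\beta Z}$ is at most $C(\beta)N^de^{\beta Z}$. Therefore
\[
\bb P\Big[\sup_{t\le s}Z_t>\e'N^d\Big]\le\exp\big\{-N^d[\beta\e'-C(\beta)s]\big\}.
\]
Given $K$ and $\e'$, choose $\beta$ and then $s$ so that the right side is at most $e^{-KN^d}$. Replacing $\eta_t$ by $\xi_t$ changes $R_t$ by at most $CZ_t/N^d$. It remains to split $[0,T]$ into intervals of length at most $s$, restarting $\xi$ on each of them, and to take $\e'$ small.
\end{proof}

The space $D([0,T],\M)$ of right-continuous trajectories with left limits is given the uniform topology.

\begin{proposition}\label{upper}
Let $\mc C\subset D([0,T],\M)$ be closed and let $\ms T\subset C_c^\infty((0,T)\times\R^d)$. Then
\[
\limsup_{N\to\infty}\frac1{N^d}\log\sup_{L,\eta}\bb P_\eta[\pi_\cdot\in\mc C]\le-\inf_\rho\,\sup_{G\in\ms T}J_G(\rho).
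\]
The infimum is over the continuous elements of $\mc C$. The supremum on the left is over all $L\in[1,\infty]$ such that the spatial support of each $G\in\ms T$ fits in a cube of side $L-1/2$.
\end{proposition}

\begin{proof}
For smooth $g$ with small support, the generator applied to $\exp\{\beta N^d\lan\pi,g\ran\}$ is at most $C(\beta,g)N^d$ times this function. As in the previous proof, this controls the modulus of continuity of $\pi_\cdot$. By the Arzel\`a--Ascoli theorem, for each $K$ there is a compact set $\mc K$ of continuous paths such that, for every neighborhood of $\mc K$ and large $N$, the trajectory lies outside it with probability at most $e^{-KN^d}$.

Fix a path $\rho$ and $G\in\ms T$. Let $J_G^\delta$ be the functional $J_G$ in which the density is replaced, in the nonlinear terms, by its average over cubes of radius $\delta$. This functional is continuous, and $J^\delta_G(\rho)\to J_G(\rho)$ as $\delta\to0$. The mean-one exponential martingale associated with $N^d\lan\pi_t,G_t\ran$ equals $\exp\{N^d[J_G^\delta(\pi_\cdot)+o(1)]\}$ at time $T$, up to finitely many terms of the type estimated in Lemma \ref{repl}.

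Hence, for every $\e>0$, $\rho$ has a neighborhood whose probability is at most
\[
e^{-N^d[J_G(\rho)-\e]}+e^{-KN^d}
\]
for large $N$. Cover $\mc C\cap\mc K$ by finitely many such neighborhoods. Together with the complement of $\mc C$ they form a neighborhood of $\mc K$, and the result follows.
\end{proof}

\begin{corollary}\label{block}
Let $\mc C\subset D([0,T],\M)$ be a closed set which contains no solution of \eqref{rd}. There exists $\mf c>0$ such that, for every finite $A\subset\Z^d$ and large $N$,
\[
\bb P_\eta\big[\tau_z\pi_\cdot\in\mc C\text{ for all }z\in A\big]\le e^{-\mf c|A|N^d}.
\]
This holds for all $\eta$ and all $L\ge1$ such that $A$ fits in a cube of side $L-1$.
\end{corollary}

\begin{proof}
Let $\mf c$ and $m$ be given by Lemma \ref{gap}. If $\tau_z\rho\in\mc C$ for all $z\in A$, then for some $i\le m$ the cost of $\rho$ in the disjoint union $O_i+A$ is at least $\mf c|A|/m$. Apply Proposition \ref{upper} with $\ms T=\bigcup_{i\le m}C_c^\infty(O_i+A)$.
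\end{proof}

When $A$ is a single point, we refer to this corollary as the hydrodynamic limit.

\begin{proposition}\label{lower}
Assume {\rm(H)}, let $L=\infty$ and fix $\e>0$. There is an integer $T_2$ such that, for large $N$,
\[
\bb P_\eta[\pi_{T_2}\in\ms D]\ge
\begin{cases}e^{-(\Gamma+\e)N^d}&\text{for every }\eta,\\ e^{-\e N^d}&\text{if $\pi(\eta)$ is active.}\end{cases}
\]
\end{proposition}

\begin{proof}
Suppose that $\pi(\eta^N)\to\gamma$, and fix a control on $[0,T]$. Multiply the rate of a jump from $x$ to $y$ by $\exp\{E(t,x/N)\cdot(y-x)/N\}$, and the birth and death rates by $e^{H^+}$ and $e^{H^-}$. The density of the new law $\bb Q$ with respect to $\bb P_{\eta^N}$ has second moment at most $e^{CN^d}$. By the Schwarz inequality, Lemma \ref{repl} and the tightness estimate remain valid under $\bb Q$.

The martingales associated with $\lan\pi_t,G_t\ran$ have variance $O(N^{-d})$. So under $\bb Q$ the trajectory converges to the solution $\rho$ of \eqref{ctrl}; the nonlinear terms are identified by Lemma \ref{repl}. For the same reason, the relative entropy of $\bb Q$, divided by $N^d$, converges to the price of the control. By the entropy inequality, if $\rho_T\in\ms D^\circ$, then $\liminf N^{-d}\log\bb P_{\eta^N}[\pi_T\in\ms D]$ is at least minus this price.

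For each $\gamma$ choose a control of price less than $\Gamma+\e$ which, followed by the flow, leads to $\ms D^\circ$. For active $\gamma$ choose one of price less than $\e$. The same control serves in a neighborhood of $\gamma$. By compactness finitely many controls suffice, and by \eqref{spread} they can be extended by $0$ to a common duration $T_2$. The uniform bounds follow by arguing along subsequences.
\end{proof}

\section{Proof of Theorems \ref{large} and \ref{small}}\label{s7}

The next lemma says that a large region filled with droplets is hard to empty.

\begin{lemma}\label{persist}
Let $\Lambda\subset\Z^d$ be a finite cube, and let $A_j\subset\Lambda$, $j\ge0$, be adapted random sets with $A_0=\Lambda$. Let $E_j$ be the set of $z\in A_j$ such that $z$, or one of its neighbors in $\Lambda$, is not in $A_{j+1}$. Suppose that, conditionally on the past up to step $j$, the event $|E_j|\ge k$ has probability at most $Ce^{-\mf ckN^d}$ for every $k$. Then, with $C'$ depending only on $C$ and $\Lambda$,
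\[
\bb P\big[|\Lambda\setminus A_j|\ge k\big]\le C'\big(e^{-\mf ckN^d}+j\,e^{-\mf c|\Lambda|N^d}\big),\qquad1\le k\le|\Lambda| .
\]
\end{lemma}

\begin{proof}
Put $m=|\Lambda|$. We have $|A_{i+1}|\ge|A_i|-|E_i|$. If $A_i\ne\varnothing$ and $E_i,\dots,E_{i+m-1}$ are empty, then $A_{i+m}=\Lambda$.

Suppose that $|\Lambda\setminus A_j|\ge k$ and that $A_i\neq\varnothing$ for all $i<j$. Since the last time at which $A_i=\Lambda$, the sizes $|E_i|$ add up to at least $k$, and no $m$ consecutive sets $E_i$ have been empty. So the sizes add up to at least $k$ over the last $mk$ steps. This has probability at most $C'e^{-\mf ckN^d}$. The same bound with $k=m$, summed over the possible first times at which $A_i=\varnothing$, gives the second term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
By exchanging particles and holes, it is enough to estimate the probability that $\lan\tau_z\pi,G\ran<g_--\e$ for all $z\in A$.

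We first claim that there is $C_1$ such that, for all $L\ge8R_0+1$, all $\eta$ and large $N$,
\begin{equation}\label{fill}
\bb P_\eta[\pi_1\in\ms D]\ge e^{-C_1N^d}.
\end{equation}
Multiply the birth rates in $N\bb B_{4R_0}$ by a large constant $\beta$. Let $g\ge\mathbf 1_{\bb B_{2R_0}}$ be smooth and supported in $\bb B_{3R_0}$. Under the new law, the expectation $f(t)$ of $\lan1-\pi_t,g\ran$ satisfies $f'\le C-\underline c\beta f$. Hence $f(1)\le C/\beta$, and $\pi_1\in\ms D$ with probability at least $1/2$ if $\beta$ is large. The relative entropy of the new law is at most $C(\beta)N^d$, and \eqref{fill} follows from the entropy inequality.

Fix $T_1$ such that \eqref{spread} holds with $r=1$ and $t=T_1$. Let $\mf c_1$ be the constant of Corollary \ref{block} for the closed set
\[
\big\{\rho:\rho_0\in\ms D,\ \tau_z\rho_{T_1}\notin\ms D^\circ\text{ for some }z\in\Z^d\text{ with }|z|\le1\big\}.
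\]
Take an integer $L_0\ge8R_0+1$ with $\mf c_1L_0^d\ge4C_1$. Let $\Lambda=\{0,\dots,l-1\}^d$, where $l\ge L_0$ is the smallest value for which $\Lambda\supset A$. Then $l\le L$. Put $A_j=\{z\in\Lambda:\tau_z\pi_{jT_1}\in\ms D\}$.

By \eqref{fill}, \eqref{spread} and the hydrodynamic limit, from any configuration we have $A_j=\Lambda$ after a fixed number of steps with probability at least $e^{-C_1N^d}/2$. So this occurs before step $j_*=\lceil e^{2C_1N^d}\rceil$, outside an event of superexponentially small probability. From then on Lemma \ref{persist} applies. Since $2C_1\le\mf c_1|\Lambda|/2$, we obtain
\[
\sup_\eta\bb P_\eta\big[|\Lambda\setminus A_{j_*}|\ge k\big]\le Ce^{-\mf c_1kN^d/2},\qquad1\le k\le|\Lambda| .
\]

By Lemma \ref{invade}, there is $T$ such that the closed set $\{\rho:\rho_0\in\ms D,\ \lan\rho_T,G\ran\le g_--\e\}$ contains no solution. Suppose that $\lan\tau_z\pi,G\ran<g_--\e$ for all $z\in A$ at time $j_*T_1+T$. Then either half of the points of $A$ are outside $A_{j_*}$, or half of them realize this closed set during the last $T$ units of time. By the previous bound and Corollary \ref{block}, this has probability at most $Ce^{-\mf c|A|N^d}$, with $\mf c$ independent of $A$. The bound is uniform in the initial configuration, so it holds for every stationary measure.
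\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{small}]
Let $\mc V=(LN)^d$. Let $\Omega_k$ be the set of configurations with $k$ particles, $\lambda_k$ the uniform probability on $\Omega_k$, and $\|\cdot\|_{p,k}$ the norm of $L^p(\lambda_k)$. Let $\mu$ be the stationary measure and $f(\eta)=\mu(\{\eta\})$.

Under $\mu(\cdot\,|\,\Omega_k)$, let $b_k$ be the mean birth rate per empty site and $d_k$ the mean death rate per particle. Both lie in $[\underline c,\bar c]$. The probability fluxes between $\Omega_k$ and $\Omega_{k+1}$ balance, so
\begin{equation}\label{balance}
\frac{\mu(\Omega_{k+1})}{\mu(\Omega_k)}=\frac{(\mc V-k)\,b_k}{(k+1)\,d_{k+1}},\qquad
\frac{\|f\|_{1,k+1}}{\|f\|_{1,k}}=\frac{b_k}{d_{k+1}} .
\end{equation}
Stationarity gives $-N^2\mc L_Kf(\eta)\le\bar c\sum_xf(\eta^x)$. Multiply by $f$, integrate over $\Omega_k$ and use the Schwarz inequality:
\[
N^2\int f\,(-\mc L_Kf)\,d\lambda_k\le\bar c\,\mc V\,\|f\|_{2,k}\max_\pm\|f\|_{2,k\pm1}.
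\]
Let $r_k=\|f\|_{2,k}/\|f\|_{1,k}$, and choose $k$ for which $r_k$ is maximal. For this $k$, \eqref{balance} gives $\|f\|_{2,k\pm1}\le(\bar c/\underline c)\|f\|_{2,k}$.

The logarithmic Sobolev inequality of Yau \cite{yau} states that
\[
\int h^2\log h^2\,d\lambda_k\le C(LN)^2\int h\,(-\mc L_Kh)\,d\lambda_k\qquad\text{if }\|h\|_{2,k}=1,
\]
with $C$ depending only on $d$. Take $h=f/\|f\|_{2,k}$. By Jensen's inequality the left side is at least $2\log r_k$. Hence $r_k\le e^{CL^2\mc V}$ for the maximizing $k$, and therefore for all $k$. By the Schwarz inequality, for every set $\mc A$,
\[
\mu(\mc A\,|\,\Omega_k)\le e^{CL^2\mc V}\lambda_k(\mc A)^{1/2}.
\]

The measure $\lambda_k$ is $\nu_{k/\mc V}$ conditioned on an event of probability at least $1/(\mc V+1)$. By the bounded differences inequality, under $\lambda_k$ the spatial average of a cylinder function $\psi$ differs from $\tilde\psi(k/\mc V)$ by more than $\delta$ with probability at most $2(\mc V+1)e^{-\mf c\delta^2\mc V}$. Taking $\delta$ to be a large multiple of $L$, we find, uniformly in $\rho=k/\mc V$,
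\[
|(1-\rho)b_k-B(\rho)|+|\rho\,d_k-D(\rho)|\le CL+o(1).
\]
Insert this in \eqref{balance}, use $b_k,d_k\in[\underline c,\bar c]$ near the endpoints, and sum the logarithms. For $L\le1/2$ we get
\[
\limsup_{N\to\infty}\max_k\big|\mc V^{-1}\log\mu(\Omega_k)+U(k/\mc V)-\min U\big|\le CL\log(1/L).
\]
Thus any limit point of the law of $\pi$ is carried by profiles whose mean $\bar\rho$ satisfies $U(\bar\rho)\le\min U+CL\log(1/L)$.

By the hydrodynamic limit on the torus \cite{dfl}, this limit point is invariant under $S_t$. If $2\pi^2/L^2>\|F'\|_\infty$, the Poincar\'e inequality shows that the gradient of every $L$-periodic solution decays exponentially. The limit point is then carried by constant profiles, and hence by zeros of $F$. There are finitely many zeros, so for small $L$ only the minimizers of $U$ remain.
\end{proof}

\section{Loss of memory}\label{s8}

In this section and the next one, $L=\infty$ and (H) holds. We begin with local equilibrium, seen from a fixed site and from a stirring path.

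\begin{lemma}\label{loceq}
Let $\psi$ be a cylinder function and $s>0$. Uniformly in $\sigma$, as $N\to\infty$,
\[
\big|\bb E_\sigma\psi(\eta_s)-\tilde\psi\big(P_s\pi(\sigma)(0)\big)\big|\le Cs+o(1),
\]
where $C$ depends only on $\psi$ and $c$. If $\psi$ does not depend on $\eta(0)$ and $Y_s$ is the stirring path from $y$, then
\[
\big|\bb E_\sigma\psi(\tau_{Y_s}\eta_s)-P_s\big[\tilde\psi(P_s\pi(\sigma))\big](y/N)\big|\le Cs+o(1).
\]
\end{lemma}

\begin{proof}
Trace the relevant sites backward along their stirring paths. These paths meet a birth or death ring with probability at most $Cs$, so we may ignore the flips. Let $X^b_s$ be the stirring path from $b$. The first expectation becomes that of $\psi$ evaluated at $(\sigma(X_s^b))_b$. By summing over the value of $Y_s$ and translating, the second becomes that of $\psi$ evaluated at $(\sigma(y+X_s^b-X_s^0))_b$.

By the local central limit theorem, it suffices to show that the joint law of finitely many $X^b_s$ is close in total variation to that of independent walks. The time which two paths spend at neighboring sites tends to $0$ in probability. By the martingale central limit theorem, the paths divided by $N$ converge to independent Brownian motions. They can thus be coupled with independent walks so that the positions at time $(1-\delta)s$ differ by $o(N)$.

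If $\delta$ is small, then with probability close to $1$ no two paths become neighbors during the remaining time, and they move as independent walks. Finally, walks which start $o(N)$ apart have laws at time $\delta s$ whose total variation distance is $o(1)$.
\end{proof}

For $y\in\Z^d$, let $\bb W^y_t(\eta,\xi)$ be the infimum, over all couplings of the laws at time $t$ of the processes started from $\eta$ and $\xi$, of
\[
\bb E\sum_xe^{|x-y|/N^2}|\eta_t(x)-\xi_t(x)| .
\]
This quantity satisfies the triangle inequality, and $\bb W^y_t\le e^{|y-y'|/N^2}\bb W^{y'}_t$. The basic coupling and Gronwall's inequality give
\begin{equation}\label{gron}
\bb W^y_{t+s}\le e^{Cs}\,\bb W^y_t .
\end{equation}
The next lemma shows that two nearby discrepancies of opposite signs can be made to cancel. In dimension $d\ge3$ this does not follow from recurrence.

\begin{lemma}\label{swap}
Let $b\in\Z^d\setminus\{0\}$ and $\delta>0$. There is a cylinder function $\phi$, independent of $\eta(0)$ and $\eta(b)$, such that $\tilde\phi\le\delta$ on $[m_--3\delta_0,m_-+3\delta_0]$ and, for large $N$,
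\[
\bb W^0_t(\eta,\eta^{0,b})\le\phi(\eta)\qquad\text{for all }\eta\text{ and }1/N\le t\le1 .
\]
\end{lemma}

\begin{proof}
Maximizing over $\eta(0)$ and $\eta(b)$ multiplies $\tilde\phi$ by a bounded factor. The exchange of $0$ and $b$ is a product of nearest-neighbor exchanges, each of which preserves $\nu_\rho$. So we may assume that $|b|=1$, $\eta(0)=1$ and $\eta(b)=0$.

Let $\omega$ be $\eta$ with the particle at $0$ removed, and run the process $\omega_t$ up to time $T/N^2$. Condition on the birth and death clocks and on the exchanges which modify $\omega_t$. The remaining bond rings are then Poisson and do not affect $\omega_t$. Let $q(x,\cdot)$ be the conditional law of the endpoint of the stirring path from $x$.

Sample the remaining rings twice, in such a way that the path from $0$ in the first copy and the path from $b$ in the second end at the same site with maximal probability. Run $\eta$ with the first copy and $\eta^{0,b}$ with the second. Each of these processes equals $\omega_t$ plus one particle on the corresponding path, unless a birth or death clock rings near that path. The expected contribution of this event is $o(1)$. Therefore
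\[
\bb W^0_{T/N^2}(\eta,\eta^{0,b})\le\bb E\sum_z|q(0,z)-q(b,z)|+o(1)=\Delta_T(\omega)+o(1),
\]
uniformly in $\omega$. Here $\Delta_T(\omega)$ is the same expectation for the pure stirring process with generator $\mc L_K$ at time $T$. The last equality holds because, up to an arbitrarily small error, only the evolution in a bounded box matters. For the same reason $\Delta_T$ is continuous in $\omega$. In view of \eqref{gron}, it remains to prove that, uniformly in $\rho$,
\begin{equation}\label{merge}
\int\Delta_T(\omega)^2\,\mathbf 1\{\omega(0)=\omega(b)=0\}\,d\nu_\rho\le C\,\frac{\log T}T,\qquad T\ge2 .
\end{equation}

Start the pure stirring process from $\nu_\rho$. Write $q_t$ for the conditional kernel at time $t$, and set $q_t(x,\cdot)=0$ if $x$ is initially occupied. The function $q_t(0,\cdot)$ is permuted at the jumps of $\omega_t$, and otherwise it solves the discrete heat equation on the empty sites. Its entropy therefore increases at rate at least
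\[
2\sum_x\mathbf 1\{\omega_t(x)=\omega_t(x+b)=0\}\big(\sqrt{q_t(0,x)}-\sqrt{q_t(0,x+b)}\big)^2 .
\]
By translation invariance and time reversal, the expectation of this sum equals that of
\[
\mathbf 1\{\omega_0(0)=\omega_0(b)=0\}\sum_z\big(\sqrt{q_t(0,z)}-\sqrt{q_t(b,z)}\big)^2 .
\]
By the Schwarz inequality, the latter expectation is at least a quarter of the left side of \eqref{merge} with $t$ in place of $T$. On the other hand, by concavity, the expected entropy at time $T$ is at most the entropy of a simple random walk, which is $O(\log T)$. Since $\Delta_t$ is non-increasing in $t$, integration over $[0,T]$ gives \eqref{merge}.
\end{proof}

\begin{lemma}\label{contract}
There is $s_0>0$, the inverse of an integer, such that the following holds for large $N$. For all $\sigma$ and $y$, $\bb W^y_{s_0}(\sigma,\sigma^y)\le2$. If
\begin{equation}\label{flat}
|P_s\pi(\sigma)-m_-|\le3\delta_0\quad\text{on }\bb B(y/N,1)\text{ for all }s\in[s_0^2,s_0],
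\end{equation}
then $\bb W^y_{s_0}(\sigma,\sigma^y)\le\vartheta:=1-\kappa s_0/2$.
\end{lemma}

\begin{proof}
The first bound follows from \eqref{gron}. For the second, name the two configurations $\sigma<\sigma'$. Use the basic coupling until the first time $\varsigma$ at which the number of discrepancies changes. Before that time the only discrepancy sits on the stirring path $Y_s$ from $y$.

This discrepancy disappears at some rate $\lambda_0$. For $b$ in a finite set, it creates at $Y_s+b$ a discrepancy of the same sign at some rate $\lambda_b^+$, and one of the opposite sign at some rate $\lambda_b^-$. These rates are cylinder functions of $\tau_{Y_s}\sigma_s$ which do not involve the origin. With $\mf f(\eta)=[1-2\eta(0)]c(\eta)$,
\[
\sum_b(\lambda_b^+-\lambda_b^-)-\lambda_0=\sum_x\big[\mf f(\tau_x\sigma'_s)-\mf f(\tau_x\sigma_s)\big].
\]
Since $\tilde{\mf f}=F$, Russo's formula shows that the $\nu_\rho$-mean of this cylinder function is $F'(\rho)$.

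At time $\varsigma$ we restart with a nearly optimal coupling. If a discrepancy of the same sign has been created, the final distance is at most $2e^{Cs_0}$, by \eqref{gron}. If the sign is opposite, the two configurations differ by an exchange, and the final distance is at most the function $\phi_b$ of Lemma \ref{swap}, evaluated at $\tau_{Y_\varsigma}\sigma_\varsigma$. The change of center from $y$ to $Y_\varsigma$ and the event $\varsigma\in[s_0-1/N,s_0]$ contribute $o(1)$. Since $\bb P[\varsigma\le s]\le Cs$, we obtain
\[
\bb W^y_{s_0}(\sigma,\sigma')\le1+\int_0^{s_0}\bb E\,\psi(\tau_{Y_s}\sigma_s)\,ds+Cs_0^2+o(1),
\]
where
\[
\psi=\sum_b(\lambda_b^+-\lambda_b^-)-\lambda_0+\sum_b\lambda_b^-\phi_b .
\]
Choose $\delta$ in Lemma \ref{swap} so that $\tilde\psi\le-\kappa$ on $[m_--3\delta_0,m_-+3\delta_0]$. This fixes $\psi$ independently of $s_0$. By Lemma \ref{loceq} and \eqref{flat}, the integral is at most $-\kappa s_0+Cs_0^2+o(1)$. It remains to take $s_0$ small.
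\end{proof}

Put $\mf n=N^{d+2}$. For $\Lambda\subset\R^d$, let $W(\Lambda)$ be the event that there is no active point $(n,z)$ with $0\le n\le\mf n$ and ${\rm dist}(z,\Lambda)\le3\mf n$.

\begin{proposition}\label{memory}
Fix $K$, and fix $\e$ in the definition of active points. The following holds for large $N$, all $\eta$ and $\xi$, and all sets $\Lambda$ of diameter at most $e^{KN^d}$. The laws at time $\mf n$ of the processes started from $\eta$ and $\xi$, restricted to $N\Lambda\cap\Z^d$, are at total variation distance at most
\[
\bb P_\eta[W(\Lambda)^c]+\bb P_\xi[W(\Lambda)^c]+e^{-KN^d}.
\]
\end{proposition}

\begin{proof}
The process is Feller and $W(\Lambda)^c$ is closed. We may therefore assume that $\eta$ and $\xi$ differ at finitely many sites. We couple the two processes along the times $js_0$.

Given two configurations $\eta$ and $\xi$, divide $\Z^d$ into cubes of side $\lfloor\sqrt N\rfloor$. In each cube, give the label $i/k$ to the $i$-th of the $k$ sites where $\eta>\xi$, and do the same for the sites where $\eta<\xi$. Pass from $\xi$ to $\eta$ by flipping these sites in increasing order of their labels. For each intermediate configuration $\sigma$ there is $u\in[0,1]$ such that, in every cube, the mass of $\sigma$ is within $2$ of that of $u\eta+(1-u)\xi$. Thus $P_{s_0^2}\pi(\sigma)$ is uniformly within $o(1)$ of a convex combination of $P_{s_0^2}\pi(\eta)$ and $P_{s_0^2}\pi(\xi)$.

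Glue together optimal couplings from Lemma \ref{contract} along this sequence of configurations. This defines one step of a Markovian coupling, which does not depend on the site $x$ considered below.

Fix $x\in N\Lambda\cap\Z^d$ and let
\[
Z_j=\sum_ye^{-|y-x|/N^2}|\eta_{js_0}(y)-\xi_{js_0}(y)| .
\]
Call step $j$ \emph{bad} if, for one of the two processes, $|P_{s_0^2}\pi_{js_0}-m_-|\ge2\delta_0$ somewhere in $\bb B(x/N,2\mf n)$. At a step which is not bad, all intermediate configurations satisfy \eqref{flat} at all $y$ with $|y-x|\le N\mf n$. So the conditional expectation of $Z_{j+1}$ is always at most $2Z_j$. At a step which is not bad it is at most $\vartheta Z_j+\e_N$, where
\[
\e_N=2\sum_{|y|>N\mf n}e^{-|y|/N^2}\le e^{-N^{d+1}/2}.
\]
Let $\beta_j$ be the number of bad steps before $j$, and $M_j=(\vartheta/2)^{\beta_j}Z_j$. Then $\bb EM_{j+1}\le\vartheta\,\bb EM_j+\e_N$, and $Z_0\le CN^{2d}$. For each fixed $k$ it follows that
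\begin{equation}\label{few}
\bb P\big[\eta_{\mf n}(x)\ne\xi_{\mf n}(x),\ \beta_{\mf n/s_0}\le k\big]\le C(k)\,e^{-N^{d+1}/2}.
\end{equation}

It remains to count bad steps. Let $js_0\ge T_0$ and $n=\lfloor js_0\rfloor-T_0$. Suppose that one of the processes has no active point at time $n$ within distance $3\mf n$ of $x/N$. Then $|S_{T_0}\pi_n-m_-|\le\delta_0$ on $\bb B(x/N,3\mf n-\sqrt d)$. By Corollary \ref{block} and a union bound over unit cubes, this process makes step $j$ bad with conditional probability at most $C\mf n^de^{-\mf cN^d}$.

Among $k$ bad steps, at least $\mf ck-C$ are caused by the same process and have disjoint time intervals $[n,js_0]$. There are at most $(\mf n/s_0+1)^k$ choices for these steps. By the Markov property, the probability that $W(\Lambda)$ holds for both processes and $\beta_{\mf n/s_0}>k$ is at most $e^{-K'N^d}$, where $K'\to\infty$ as $k\to\infty$. Combine this with \eqref{few} and sum over $x$.
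\end{proof}

\section{Proof of Theorem \ref{avrami}}\label{s9}

We first locate the origin of the active points. Given $v>v_*$ and an integer $h$, call $(n',z')$ a \emph{parent} of $(n,z)$ if it is active and
\[
\max\{0,n-h\}\le n'<n,\qquad|z'-z|\le v(n-n').
\]
A \emph{seed} is an active point with no parent. By following parents, every active point is connected to a seed.

\begin{lemma}\label{seed}
For $\e>0$ and $v>v_*$ there is $h$ such that, for a prepared initial sequence and large $N$, each point $(n,z)$ is a seed with probability at most $e^{-(\Gamma-3\e)N^d}$.
\end{lemma}

\begin{proof}
Call a point \emph{strictly active} if the inequality which defines active points is strict. We use two facts about a path of cost at most $\Gamma-2\e$ for which $(0,0)$ is active.

(A) There is $h_1$ such that, if the path is defined on $[-h_1,0]$, it has a strictly active point $(n,z)$ with $-h_1\le n<0$ and $|z|\le h_1$. Otherwise Lemma \ref{compact} produces a path on $(-\infty,0]$, of cost at most $\Gamma-2\e$, with $\rho_0$ active and with no strictly active point at negative times. Since $\Psi(\rho_0)<\e$, this contradicts Lemma \ref{ancient}.

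(B) Fix $v_1\in(v_*,v)$. There are $h_2$ and $\mf c$ such that either some point $(-h_2,z)$ with $|z|\le v_1h_2$ is strictly active, or the cost on $[-h_2,0]$ is at least $\mf c$. This follows from Lemma \ref{speed}(ii), applied to $S_{T_0}\rho_{-h_2}$, and from Lemma \ref{gap}.

Consider such a path on $[-h,0]$, with $h$ large. Starting from $(0,0)$, move backward by a step of type (B) when one is available, and of type (A) otherwise. Stop at the first point $(n,z)$ with $n\le-h/2$. Each step of type (A) accounts for a cost $\mf c$ on an interval of length $h_2$, so there are at most $h_2\Gamma/\mf c$ of them. Hence
\[
|z|\le v_1|n|+h_1h_2\Gamma/\mf c\le v|n| .
\]
Thus, on the closed set of paths for which $(0,0)$ is active and no point with $-h\le n<0$ and $|z|\le v|n|$ is strictly active, the cost is at least $\Gamma-2\e$. Proposition \ref{upper} and the Markov property give the lemma for $n\ge h$.

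Let now $n<h$. By Lemma \ref{ancient}, a path from $m_-$ to an active profile costs at least $\Gamma-\e$. By Lemma \ref{compact}, it costs at least $\Gamma-2\e$ if it starts close enough to $m_-$ and has duration $n$. Apply Proposition \ref{upper} again.
\end{proof}

Let $\alpha=\Gamma/[8(d+1)]$ and $\ell=\lceil e^{\alpha N^d}\rceil$. The next lemma describes growth over exponentially long times.

\begin{lemma}\label{growth}
Let $v<v_*$ and let $\mc O_+$ be a neighborhood of $m_+$. Then $\bb P_\eta[\tau_\theta\pi_t\in\mc O_+]\to1$, uniformly over $\pi(\eta)\in\ms D$, $\ell\le t\le e^{\Gamma N^d}$ and $|\theta|\le vt$.
\end{lemma}

\begin{proof}
Take $v<v_2<v_1<v_*$. Take $T_1$ as in Lemma \ref{speed}(i) for $v_1$, with $(v_1-v_2)T_1\ge1+2\sqrt d$. Let $\mf c$ be the constant of Corollary \ref{block} for the set
\[
\big\{\rho:\rho_0\in\ms D,\ \tau_z\rho_{T_1}\notin\ms D^\circ\text{ for some }z\in\Z^d\text{ with }|z|\le v_1T_1\big\}.
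\]
Let $\Lambda\ni0$ be a cube of $\Z^d$ with $\mf c|\Lambda|>\Gamma$. By \eqref{spread} and the hydrodynamic limit, at some fixed time $T$ all points of $\Lambda$ are droplets with probability tending to $1$.

Choose $z_j\in\Z^d$ with $z_0=0$ and $|z_{j+1}-z_j|\le v_1T_1-1$, such that $z_j=\lfloor\theta\rfloor$ for $jT_1\ge vt/v_2+T_1$. Lemma \ref{persist} applies to the sets
\[
A_j=\{z\in\Lambda:\tau_{z_j+z}\pi_{T+jT_1}\in\ms D\}.
\]
So for any fixed $k$, with probability tending to $1$, there is a droplet at $\lfloor\theta\rfloor$ at a prescribed time in $[t-k-T_1,t-k]$. For large $k$, the conclusion follows from Lemma \ref{invade}, the bound $\limsup_{s\to\infty}S_s1\le m_+$, and the hydrodynamic limit.
\end{proof}

\subsection{The time scale}

Tile $\R_+\times\R^d$ with translates of $Q_0=[0,\ell)\times[0,\ell^3)^d$, called \emph{blocks}. The blocks with time range $[j\ell,(j+1)\ell)$ form \emph{layer} $j$. The \emph{core} of $Q_0$ is $[\mf n,\ell)\times[\ell^2,\ell^3-\ell^2)^d$, and the other cores are its translates. Let $A_Q$ be the event that some integer point in the core of $Q$ is a droplet.

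Fix a prepared sequence $\bar\eta^N$ which has period $N$ in each direction, and define
\begin{equation}\label{deft}
p_N=\bb P_{\bar\eta^N}[A_{Q_0}],\qquad t_N=\big(|Q_0|/p_N\big)^{1/(d+1)} .
\end{equation}
Let $\e>0$. A droplet is active, so it is connected to a seed. Lemma \ref{seed} gives $p_N\le C|Q_0|e^{-(\Gamma-3\e)N^d}$.

For a lower bound, consider the points of the core on a grid of mesh $T_2$ in time and $\mf n$ in space. Condition on the past up to one grid time. By Proposition \ref{lower}, each point at the next grid time is a droplet with probability at least $e^{-(\Gamma+\e)N^d}$. By (P), these events are independent up to a superexponentially small error. Since $|Q_0|e^{-\Gamma N^d}\to0$, it follows that $p_N\ge|Q_0|e^{-(\Gamma+2\e)N^d}$.

These two bounds prove \eqref{tN}. In particular $p_N\to0$, and $\ell^4\le t_N$ for large $N$.

\subsection{The first droplet}

Fix $\e=\alpha/20$ and $v'<v_*<v$. Fix points $(t_i,\theta_i)=(t_i^N,\theta_i^N)$ as in the theorem. Let $\bb K_v=\bigcup_i\bb K_v(s_i,y_i)$ and
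\[
\ms R=\bigcup_i\big\{(t,\theta):0\le t\le t_i,\ |\theta-\theta_i|\le v(t_i-t)+\ell\big\}.
\]
The parents of a point of $\ms R$ lie in $\ms R$.

Let $\ms Q$ be the set of blocks whose $\ell^2$-neighborhood in $\R_+\times\R^d$ is contained in $\ms R$ and contains none of the points $(t_i,\theta_i)$. Then $|\ms Q|\,p_N\to|\bb K_v|$. Let $J\le\infty$ be the first layer in which $A_Q$ occurs for some $Q\in\ms Q$. Let $\Lambda_j\subset\R^d$ be the union of the bases of the blocks of $\ms Q$ in layer $j$, and let $W_j$ be the event $W(\Lambda_j)$ shifted by time $j\ell$.

Call a point \emph{deep} if it lies in the core of a block of $\ms Q$, at distance at least $e^{3\e N^d}$ from the complement of that core. The number of integer points of $\ms R$ which are not deep is at most $Ct_N^{d+1}e^{3\e N^d}/\ell$. By Lemma \ref{seed} and \eqref{tN}, the expected number of seeds among them is at most $Ce^{(7\e-\alpha)N^d}$, which tends to $0$.

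Let $n_1<n_2<\cdots$ be the times at which $\ms R$ contains an active point, with $n_r=\infty$ if there are fewer than $r$ such times. Let $(n_r,z_r)$ be the first active point of $\ms R$ at time $n_r$ in lexicographic order. Put $M=\lceil e^{2\e N^d}\rceil$. Apply Proposition \ref{lower} at the stopping times $n_r$, for $r$ a multiple of $T_2$. The probability that $n_M<\infty$ and that none of the points $(n_r+T_2,z_r)$, $r\le M$, is a droplet is at most $(1-e^{-\e N^d})^{\lfloor M/T_2\rfloor}$, which tends to $0$.

Let $\mc G$ be the event that all seeds in $\ms R$ are deep and that, if $n_M<\infty$, one of these $M$ points is a droplet. We have shown that $\bb P[\mc G]\to1$. We claim that on $\mc G$:
\begin{itemize}
\item[(a)] $W_j$ holds for every $j\le J$;
\item[(b)] if $J=\infty$, all active points of $\ms R$ lie in blocks of $\ms Q$.
\end{itemize}
Indeed, an active point of $\ms R$ at a time $n\le n_M$ is connected to a deep seed in at most $M$ steps, each of length at most $(1+v)h$. It therefore lies in a core, at distance more than $T_2$ from the complement of that core. If $n_M=\infty$, this gives (a) and (b). If $n_M<\infty$, some droplet $(n_r+T_2,z_r)$ with $r\le M$ lies in the same core as $(n_r,z_r)$. Then $J<\infty$ and $J\ell+\mf n<n_M$, and (a) follows.

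We now compute the law of $J$. Let $Y_j$ be the vector of the indicators of the events $A_Q$, for $Q\in\ms Q$ in layer $j$, and let $k_j$ be its length. By (P), up to a superexponentially small error, $Y_j$ depends on $\eta_{j\ell+\mf n}$ only through its restriction to $N\Lambda_j$. Also by (P), if the process were restarted from $\bar\eta^N$ at time $j\ell$, the entries of $Y_j$ would be, up to such an error, independent Bernoulli variables with parameter $p_N$.

By Proposition \ref{memory}, the total variation distance between the law of $Y_j$ given $\mc F_{j\ell}$ and this product law is at most
\[
\bb P[W_j^c\,|\,\mc F_{j\ell}]+e_j,\qquad e_j=\bb P_{\bar\eta^N}[W(\Lambda_j)^c]+e^{-\Gamma N^d}.
\]
There are $O(t_N/\ell)$ layers to consider. Under $\bb P_{\bar\eta^N}$, an active point before time $\mf n$ is connected to a seed within distance $C\mf n$. So Lemma \ref{seed} gives
\[
\sum_je_j\le Ct_N^{d+1}(\mf n/\ell)\,e^{-(\Gamma-3\e)N^d}+o(1)\longrightarrow0 .
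\]
Let $G_j=\{J\ge j\}\cap W_0\cap\dots\cap W_{j-1}$, an event in $\mc F_{j\ell}$. Then
\[
\big|\bb P[G_{j+1}]-(1-p_N)^{k_j}\,\bb P[G_j]\big|\le2\,\bb P[G_j\cap W_j^c]+e_j .
\]
The events $G_j\cap W_j^c$ are disjoint, and by (a) they are contained in $\mc G^c$. Summing the errors, we obtain
\begin{equation}\label{void}
\bb P[J=\infty]=(1-p_N)^{|\ms Q|}+o(1)\longrightarrow e^{-|\bb K_v|}.
\end{equation}

Let $\ms Q'$ be the set of blocks of $\ms Q$ which are not contained in
\[
\ms R'=\bigcup_i\big\{(t,\theta):0\le t\le t_i-\ell,\ |\theta-\theta_i|\le v'(t_i-t)\big\}.
\]
The same comparison shows that the probability that $A_Q$ occurs for some $Q\in\ms Q'$ in layer $J$ is at most $|\ms Q'|p_N+o(1)$. This quantity converges to $|\bb K_v\setminus\bb K_{v'}|$.

\subsection{Conclusion}

Let $\mc O_-$ and $\mc O_+$ be disjoint neighborhoods of $m_-$ and $m_+$, and write $\pi^i=\tau_{\theta_i}\pi_{t_i}$.

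On $\mc G\cap\{J=\infty\}$, by (b), for each fixed $k$ there is no active point at time $\lfloor t_i\rfloor-k$ within distance $\ell$ of $\theta_i$. Take $k$ large. By the Markov property at that time, comparison with the ODE and the hydrodynamic limit, the probability that there is no such active point and yet $\pi^i\notin\mc O_-$ tends to $0$. By \eqref{void},
\[
\liminf_{N\to\infty}\bb P[\pi^i\in\mc O_-\text{ for all }i]\ge e^{-|\bb K_v|}.
\]
On the other hand, $\ms R'$ contains a droplet with probability at least $1-e^{-|\bb K_v|}-|\bb K_v\setminus\bb K_{v'}|-o(1)$. Apply Lemma \ref{growth} at the first droplet in each of the sets whose union is $\ms R'$. This gives
\[
\liminf_{N\to\infty}\bb P[\pi^i\in\mc O_+\text{ for some }i]\ge1-e^{-|\bb K_v|}-|\bb K_v\setminus\bb K_{v'}| .
\]
Let $v\downarrow v_*$ and $v'\uparrow v_*$. The two events are disjoint, so their probabilities converge to $e^{-|\bb K_{v_*}|}$ and $1-e^{-|\bb K_{v_*}|}$.

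This holds for every subfamily of the points. For a single point it shows that $\pi^i\in\mc O_-\cup\mc O_+$ with probability tending to $1$. The convergence to $\Xi$ then follows by inclusion--exclusion.

Finally, $|\bb K_{v_*}(s,0)|=\lambda s^{d+1}$. To obtain the limit of the law of $\eta_{st_N}$, apply the convergence just proved at time $st_N-s'$, use the first estimate of Lemma \ref{loceq} over the remaining time $s'$, and let $s'\to0$. \qed

\section{A counterexample}\label{s10}

We prove here the second assertion of Theorem \ref{small}. Consider the two neighbors of a site in the first coordinate direction. An empty site is filled at rate $1+\beta$, $7$ or $23$ when $0$, $1$ or $2$ of these neighbors are occupied. An occupied site is emptied at rate $1$, $8$ or $21$ when $0$, $1$ or $2$ of them are empty. For $0\le\beta\le2/3$ these rates are attractive, and
\begin{align*}
B(\rho)&=(1+\beta)(1-\rho)^3+14\rho(1-\rho)^2+23\rho^2(1-\rho),\\
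D(\rho)&=\rho^3+16\rho^2(1-\rho)+21\rho(1-\rho)^2 .
\end{align*}
The Bernstein coefficients of these cubics are $(1+\beta,14/3,23/3,0)$ and $(0,7,16/3,1)$. Both sequences are concave, and hence so are $B$ and $D$. Moreover,
\[
F(\rho)=(2\rho-1)-2(2\rho-1)^3+\beta(1-\rho)^3 .
\]

Let first $\beta=0$. The stable zeros of $F$ are $m_\pm=(1\pm2^{-1/2})/2$, and $V(m_+)=V(m_-)$. Write $B=B_0+q$ and $D=D_0+q$, with $q(\rho)=2\rho^2(1-\rho)$. Then $D_0(\rho)=B_0(1-\rho)$, so that
\[
U(m_+)-U(m_-)=\int_{1/2}^{m_+}\Big\{\log\frac{B_0(\rho)+q(1-\rho)}{D_0(\rho)+q(1-\rho)}-\log\frac{B_0(\rho)+q(\rho)}{D_0(\rho)+q(\rho)}\Big\}\,d\rho .
\]
On $(1/2,m_+)$ we have $B_0>D_0$ and $q(1-\rho)<q(\rho)$. The integrand is therefore positive, and $U(m_-)<U(m_+)$.

This strict inequality persists for small $\beta>0$. On the other hand, $V(m_-)-V(m_+)=\int_{m_-}^{m_+}F$ has derivative $\int_{m_-}^{m_+}(1-\rho)^3\,d\rho>0$ at $\beta=0$. So for small $\beta>0$, the unique global minimizer of $U$ is $m_-$ and that of $V$ is $m_+$. This completes the proof of Theorem \ref{small}.

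For $d=1$ and every $L$, the rates $L^2c$ satisfy the hypotheses of the main theorems of \cite{flt}, because $B$ and $D$ are concave and $F$ has three simple real zeros. The stationary state concentrates on $m_-$ for $L\le L_1$ and on $m_+$ for $L\ge L_0$. In infinite volume the phase $m_-$ decays as described in Theorem \ref{avrami}.

\end{document}
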